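\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath, amssymb}
\usepackage[colorlinks=true,urlcolor=blue]{hyperref}

\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Gram}{\mathrm{Gram}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cJ}{\mathcal{J}}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Im}{\mathrm{Im}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rk}[theorem]{Remark}

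\numberwithin{equation}{section}

\begin{document}

\title[Generic holonomy and almost maximal volume growth]{A Ricci-flat $4$-manifold with generic holonomy\\ and almost maximal volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bando-Kasue-Nakajima conjecture predicts that a complete Ricci-flat $4$-manifold with volume growth $r^4$ has special holonomy. We construct a smooth, complete, simply connected Ricci-flat $4$-manifold with holonomy $\SO(4)$ and volume growth $r^{4-o(1)}$. It arises as a limit of Ricci-flat ALE metrics with holonomy $\SO(4)$ on smooth $4$-manifolds. These metrics are smooth except possibly for a cone angle along a chain of $2$-spheres, and this angle tends to $2\pi$. The conjecture itself remains open.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the relation between volume growth and holonomy for complete Ricci-flat $4$-manifolds. In such a manifold, balls of radius $r$ have volume $O(r^4)$. If this rate is attained, then by \cite{BKN,CN} the manifold is asymptotically locally Euclidean (ALE), i.e., it converges at a polynomial rate to a flat cone $\R^4/\Gamma$. The hyper-K\"ahler examples were classified by Kronheimer \cite{Kro1,Kro2}, and the Bando-Kasue-Nakajima conjecture \cite{BKN} says that there are no other simply connected ones. In short, maximal volume growth should force special holonomy. This is known under extra hypotheses on the topology \cite{LV,Nak}, on the deformation theory \cite{Law}, or on the existence of a compatible structure \cite{Gho,Li}, and for toric metrics with $\Gamma \subset \SU(2)$ \cite{ADN}. One of the few general facts is the theorem of Biquard-Hein \cite{BH} that the renormalized volume is negative unless the space is a flat cone. We neither prove nor disprove the conjecture. What we show is that it becomes false if either the volume growth exponent or the smoothness of the metric is relaxed by an arbitrarily small amount.

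Our first main result concerns the exponent.

\begin{mtheorem}\label{th:growth}
There exists a smooth, complete, simply connected Ricci-flat $4$-manifold $(M,g)$ with holonomy $\SO(4)$ such that for some $p \in M$, some $C>0$, and all $r \gg 1$,
\begin{equation}\label{eq:main}
\vol_g(B_r(p)) \geq r^4 \exp(-C\sqrt{\log r}\,\log\log r).
\end{equation}
In particular, $\vol_g(B_r(p))/r^{4-\epsilon} \to \infty$ for every $\epsilon > 0$.
\end{mtheorem}

The manifold $M$ is an explicit infinite plumbing of $2$-spheres, and $g$ is invariant under a $2$-torus. Since $b_2(M) = \infty$, the volume growth is not maximal.

There are by now many complete Ricci-flat $4$-manifolds with holonomy $\SO(4)$. Besides the Schwarzschild, Kerr, and Taub-bolt metrics, they include the instantons of Chen-Teo \cite{CT} and Li-Sun \cite{LS}, and periodic metrics with Kasner asymptotics \cite{KRWY,Ozu}. In all of the examples that we know of, the volume growth is at most cubic. Growth rates strictly between $r^3$ and $r^4$ do occur among the metrics of Anderson-Kronheimer-LeBrun \cite{AKL}, as shown by Hattori \cite{Hat}, but these are hyper-K\"ahler.

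We obtain $g$ as a limit of metrics that are genuinely ALE and that come arbitrarily close to being counterexamples to the conjecture. This is our second main result.

\begin{mtheorem}\label{th:cone}
For every sufficiently large integer $K$ there exist a smooth, simply connected, non-spin $4$-manifold $M_K$, a finite chain $\Sigma_K \subset M_K$ of embedded $2$-spheres, and a smooth Ricci-flat metric $g_K$ on $M_K \setminus \Sigma_K$ with the following properties.

{\rm (1)} The metric $g_K$ is {\rm ALE}, with a cyclic group $\Gamma_K$ of order $> 2K$ at infinity.

{\rm (2)} It has the same cone angle $2\pi\beta_K$ along all spheres of $\Sigma_K$, and
\begin{equation*}
1 - \frac{1}{|\Gamma_K|} \leq \beta_K \leq 1.
\end{equation*}

{\rm (3)} Its restricted holonomy group is $\SO(4)$.
\end{mtheorem}

We do not know whether $\beta_K = 1$ for some $K$, which would disprove the conjecture. For comparison, the K\"ahler metrics in the family that we use exhibit a gap: if all of their cone angles lie in $(\frac{4\pi}{3},2\pi]$, then they are smooth (Remark \ref{rk:gap}).

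The proofs have three ingredients. The first is an explicit family of toric Ricci-flat ALE metrics with cone angles. The idea of expressing these metrics by Hankel determinants of a positive measure on the fixed points is taken from Andersson-Dahl-Nilsson \cite{ADN}. In Section \ref{sec:hankel} we prove what we need about this family from scratch. The general plan of removing cone angles by varying the rod lengths while controlling the bubbling is that of Li-Sun \cite{LS}.

The second ingredient is a convex minimization problem on the period domain of the intersection form, whose minimum value is the cone angle (Section \ref{sec:period}). Convexity allows us to estimate the actual solution by comparing it with test points.

The third and main ingredient is the choice of the manifold (Section \ref{sec:chain}). Informally, we take a row of Gibbons-Hawking centers \cite{GH} and place a fixed number of small Schwarzschild black holes between any two neighbors. The black holes push the centers apart, while a twist at the beginning of the row pulls them together. We first prove that no group of centers can collide. Using the strong Szeg\H{o} theorem, we then prove that a large number of black holes screen each other almost completely. The forces can then only balance if the distances between the centers grow faster than any polynomial, and this gives \eqref{eq:main}. The theorems are proved in Section \ref{sec:proofs}, and we end with a few comments on the smooth ALE case.

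\section{Toric Ricci-flat metrics}\label{sec:hankel}

\subsection{Chains}\label{sec:chains}

Write $[v,w] = \det(v,w)$. A \emph{chain} is a finite or infinite sequence $v = (v_0,v_1,\ldots)$ in $\R^2$ with $d_j := [v_{j-1},v_j] > 0$. If consecutive vectors are merely independent, we tacitly change their signs to obtain a chain. A \emph{subchain} is a segment $(v_a,v_{a+1},\ldots,v_b)$ with $b \geq a+2$. A chain is \emph{unimodular} if $v_j \in \Z^2$ and $d_j = 1$ for all $j$. In this case $v_{j-1}+v_{j+1} = b_jv_j$ with $b_j \in \Z$.

Let $\bH = \{\zeta = z+i\rho : \rho \geq 0\}$. Points $z_1<z_2<\cdots$ without accumulation divide $\partial\bH$ into \emph{rods} $I_0 = (-\infty,z_1]$ and $I_j = [z_j,z_{j+1}]$, with $I_n = [z_n,\infty)$ if there are only $n$ points. Given a unimodular chain $v$, let $M(v)$ be the quotient of $\bH \times \R^2/2\pi\Z^2$ obtained by collapsing the circle generated by $v_j$ over $I_j$. Let $y$ be the coordinate on $\R^2$. If we put
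\begin{equation}\label{eq:chart}
\zeta - z_j = \tfrac12(s_1+is_2)^2, \quad y = \vartheta_1v_{j-1}+\vartheta_2v_j,
\end{equation}
then the charts $(s_1e^{i\vartheta_1},s_2e^{i\vartheta_2})$ make $M(v)$ a smooth simply connected $4$-manifold. The preimages $D_j$ of the compact rods are embedded spheres of self-intersection $-b_j$, and they form a basis of $H_2(M(v))$. A torus invariant metric has \emph{cone angles} $2\pi\beta_j$ along the rods if in each chart its expression in terms of $(s_1,\beta_{j-1}\vartheta_1,s_2,\beta_j\vartheta_2)$ is that of a smooth metric in bipolar coordinates.

\subsection{Hankel determinants}

Fix $z_1<\cdots<z_n$, weights $w_j>0$, and an integer $0 \leq k<n$. Let $\mu = \sum w_j\delta_{z_j}$ and let $x$ denote the coordinate on its support. For a complex function $\phi(x)$ put
\begin{equation}\label{eq:tau}
\tau_k[\phi] := \det\Big(\int x^{p+q}\phi\,d\mu\Big)_{0\leq p,q<k} = \sum_{|S|=k}\Delta_S^2\prod_{j\in S}w_j\phi(z_j),
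\end{equation}
where $\Delta_S$ is the Vandermonde determinant of $(z_j)_{j\in S}$. Then $P^\phi(s) := \tau_k[(s-x)\phi]$ is a polynomial of degree $\leq k$ with $s^k$-coefficient $\tau_k[\phi]$. By expanding, we see that $\int P^\phi\psi\phi\,d\mu$ is the sum \eqref{eq:tau} for $\tau_{k+1}[\phi]$, with each term multiplied by the divided difference of $\psi$ on $(z_j)_{j\in S}$. This gives the following classical formulas, valid for all polynomials $q = q_kx^k+\cdots+q_0$:
\begin{equation}\label{eq:heine}
\int P^\phi q\,\phi\,d\mu = q_k\,\tau_{k+1}[\phi], \quad \int \frac{P^\phi q\,\phi}{s-x}\,d\mu = q(s)\,\tau_{k+1}\Big[\frac{\phi}{s-x}\Big].
\end{equation}
Fix $L \in \SL(2,\R)$ and let $\bv[\phi] := L(\tau_k[\phi],\tau_{k+1}[\phi])$. The first formula implies that
\begin{equation}\label{eq:bilinear}
[\bv[\phi],\bv[\psi]] = \int P^\phi P^\psi(\psi-\phi)\,d\mu.
\end{equation}

\begin{definition}
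Let $\epsilon_j(z_i) = 1$ for $i\leq j$ and $\epsilon_j(z_i) = -1$ for $i>j$. We call $v_j = \bv[\epsilon_j]$ $(0 \leq j\leq n)$ a \emph{Hankel chain} with turning points $z_1,\ldots,z_n$.
\end{definition}

Put $B_j = \tau_k[|z_j-x|] > 0$. Then $|P^\phi(z_j)| \leq B_j$ whenever $|\phi|\leq 1$, and $P^{\epsilon_{j-1}}(z_j) = P^{\epsilon_j}(z_j) = B_j$. Thus, by \eqref{eq:bilinear},
\begin{equation}\label{eq:dj}
d_j = 2w_jB_j^2 > 0, \quad |[v_0,v_n]| \leq d_1+\cdots+d_n.
\end{equation}
By rescaling $\mu$, one sees that a Hankel chain remains a Hankel chain if we apply an element of $\mathrm{GL}^+(2,\R)$ to it, or if we translate and dilate its turning points.

We also need a description in terms of flags. Identify $L^2(\mu)$ with $\R^n$ using the normalized characteristic functions of the $z_j$. Let $V\subset V'$ be the spaces of polynomials of degree $<k$ and $\leq k$, with orthogonal projections $\Pi_V,\Pi_{V'}$. Let $\det_j$ denote the $j$-th leading principal minor, and put
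\begin{equation}\label{eq:hat}
\hat v_j := ({\det}_j(1-2\Pi_V),\ {\det}_j(1-2\Pi_{V'})).
\end{equation}
These are the determinants of the compressions of $-\epsilon_j$ to $V$ and $V'$, which equal $\tau_k[-\epsilon_j]/\tau_k[1]$ and $\tau_{k+1}[-\epsilon_j]/\tau_{k+1}[1]$. Hence
\begin{equation}\label{eq:flag}
[v_i,v_j] = -\tau_k[1]\,\tau_{k+1}[1]\,[\hat v_i,\hat v_j].
\end{equation}

\subsection{The metric}

For $\zeta \in \bH$ let $r = |\zeta-x|$ and $\theta = (\zeta-x)/r$, with values $r_j,\theta_j$ at $x = z_j$. Note that $\theta = \epsilon_j$ on the interior of $I_j$. Define
\begin{equation*}
A = \tau_{k+1}[1/r], \quad B = \tau_k[r], \quad U = AB, \quad \bC = \bv[\theta],
\end{equation*}
\begin{equation}\label{eq:metric}
g = U|d\zeta|^2 + U^{-1}|[\bC,dy]|^2.
\end{equation}
For $k=0$ this is the Gibbons-Hawking metric with potential $U = \sum w_j/r_j$.

\begin{proposition}\label{p:metric}
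{\rm (1)} We have $[\bar\bC,\bC] = 2i\rho U$, so the volume form of $g$ is $U\rho\,dz\,d\rho\,dy_1\,dy_2$. Moreover, $2r_jU \to d_j$ as $\zeta\to z_j$, and there are functions $p_j\geq 0$ with $\sum p_j = 1$ such that
\begin{equation}\label{eq:Ubounds}
U \leq \sum \frac{d_j}{2r_j}, \quad d\log U = -\sum p_j\,d\log r_j.
\end{equation}

{\rm (2)} The metric $g$ is Ricci-flat.

{\rm (3)} Suppose that $v^\circ = (\beta_jv_j)$ is unimodular for some $\beta_j>0$ with $\beta_0=\beta_n=1$. Then $g$ is an {\rm ALE} metric on $M(v^\circ)$ with cone angles $2\pi\beta_j$, whose group at infinity is cyclic of order $|[v_0,v_n]|$.
\end{proposition}

\begin{proof}
(1) Let $P = P^\theta$ and $\bar P = P^{\bar\theta}$. Since $\bar P(\zeta) = B$ and $\theta/(\zeta-x) = 1/r$, \eqref{eq:heine} gives
\begin{equation*}
U = \int |P|^2\,\frac{d\mu}{r}.
\end{equation*}
Together with \eqref{eq:bilinear} and \eqref{eq:dj}, this proves everything except the formula for $d\log U$.

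Let $T$ denote multiplication by $1/(\zeta-x)$, and let $\Pi$ be the orthogonal projection of the complex Hilbert space $L^2(r^{\pm1}\mu)$ onto the polynomials of degree $<l$. Differentiating a Gram determinant yields
\begin{equation}\label{eq:gramder}
\partial_\zeta\log\tau_l[r^{\pm1}] = \pm\tfrac12\tr(\Pi T\Pi), \quad \partial_\zeta\partial_{\bar\zeta}\log\tau_l[r^{\pm1}] = \tfrac14\|(1-\Pi)T\Pi\|_{\rm HS}^2.
\end{equation}
Multiplication by $\bar\zeta-x$ is an isometry $L^2(r\mu)\to L^2(\mu/r)$ that commutes with $T$. By \eqref{eq:heine} it maps the polynomials of degree $<k$ onto the orthogonal complement of $P$ in the polynomials of degree $\leq k$. Therefore
\begin{equation}\label{eq:dU}
\partial_\zeta U = -\frac12\int\frac{|P|^2}{\zeta-x}\,\frac{d\mu}{r},
\end{equation}
which is the desired formula with $p_j = w_j|P(z_j)|^2/(r_jU)$.

(2) We may assume that $L=\mathrm{Id}$. Write $\bC = (C_1,C_2)$ and $\sigma = C_2/C_1$. Then $\Im\sigma = \rho U/|C_1|^2$ and
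$$g = U|d\zeta|^2+\frac{\rho}{\Im\sigma}|dy_2-\sigma\,dy_1|^2.$$
View $\sigma$ as a map to the hyperbolic plane. Let $\gamma = |d\sigma|^2/(\Im\sigma)^2$, let $\mathcal{T} = \mathrm{div}(\rho\,d\sigma)$ be the weighted tension field, and let $\Lambda = \log(U\sqrt\rho)$. By the classical Weyl-Papapetrou reduction (see \cite{Har,LS}), $g$ is Ricci-flat if $\mathcal{T} = 0$ and $\Lambda_\zeta = i\rho\gamma_{\zeta\zeta}$.

Put $X = P(\zeta) = \tau_k[r\theta^2]$ and $Y = \tau_{k+1}[\bar\theta^2/r]$. Differentiating \eqref{eq:bilinear} and using \eqref{eq:heine}, we get $[\bC,\partial_\zeta\bC] = \frac12XA$ and $[\bar\bC,\partial_\zeta\bar\bC] = -\frac12BY$. Hence
\begin{equation*}
\gamma_{\zeta\zeta} = -\frac{XY}{4\rho^2U}, \quad \gamma_{\zeta\bar\zeta} = \frac{|X/B|^2+|Y/A|^2}{8\rho^2}.
\end{equation*}
Now $\bar\theta^2 = 1-2i\rho T$. By \eqref{eq:heine} and \eqref{eq:dU}, $XY = \int|P|^2\bar\theta^2r^{-1}d\mu = U+4i\rho\,\partial_\zeta U$, which says that $\Lambda_\zeta = i\rho\gamma_{\zeta\zeta}$. Next, $\bar\theta^2$ is unitary and $(1-\Pi)\bar\theta^2\Pi$ has rank at most $1$, so its squared norm is $1-|\det(\Pi\bar\theta^2\Pi)|^2$, where the determinant is taken on the image of $\Pi$. Thus \eqref{eq:gramder} gives
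$$16\rho^2\,\partial_\zeta\partial_{\bar\zeta}\log U = 2-|X/B|^2-|Y/A|^2, \quad\text{i.e.,}\quad \Lambda_{\zeta\bar\zeta} = -\tfrac12\gamma_{\zeta\bar\zeta}.$$
Comparing our two formulas for $\Lambda$, we obtain
$$0 = \partial_{\bar\zeta}(i\rho\gamma_{\zeta\zeta})+\tfrac12\gamma_{\zeta\bar\zeta} = \tfrac i2\langle\mathcal{T},d\sigma(\partial_\zeta)\rangle.$$
So $\mathcal{T}=0$ wherever $d\sigma$ has rank $2$, which is wherever $|X/B|\neq|Y/A|$. As $\mathcal{T}$ is real analytic in $(\zeta,z_j,w_j)$, it suffices to find one such point for each $(k,n)$. If $k=0$ and $n\geq2$, then $|X|=B$ and $|Y|<A$. If $k\geq1$ and $n=k+1$, then $|Y|=A$ and $|X|<B$, and the case $n>k+1$ follows by letting $w_j\to0$ for $j>k+1$. If $n=1$, then $g$ is flat.

(3) Use the coordinates \eqref{eq:chart} for the chain $v$. Let $\bC^\pm$ be obtained from $\bC$ by replacing $\theta_j$ with $\pm1$. Away from the other turning points, $\bC^\pm$ is analytic in $(z,\rho)$, is conjugated by $\rho\mapsto-\rho$, and satisfies $\bC^+=v_j$ and $\bC^-=v_{j-1}$ along $I_{j-1}\cup I_j$. Also, $\tilde U = 2r_jU$ is a positive analytic function of $(s_1^2,s_2^2)$. Since $\bC$ is affine in $\theta_j$, we have $(s_1-is_2)\bC = s_1\bC^+-is_2\bC^-$. It follows that
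\begin{equation}\label{eq:local}
g = \tilde U(ds_1^2+ds_2^2)+\tilde U^{-1}|s_1a_1\,d\vartheta_1+is_2a_2\,d\vartheta_2|^2,
\end{equation}
where $a_1,a_2$ have the form $a'+is_1s_2a''$ with $a',a''$ real and analytic in $(s_1^2,s_2^2)$. The identity $[\bar\bC,\bC]=2i\rho U$ gives $|\mathrm{Re}(a_1\bar a_2)| = d_j\tilde U$. On $\{s_1=0\}$ we have $|a_2|=d_j$ and hence $|a_1|=\tilde U$. Likewise $|a_2|=\tilde U$ on $\{s_2=0\}$. Thus $g$ is the sum of $\tilde U$ times the flat metric and a quadratic form in $s_1^2d\vartheta_1$ and $s_2^2d\vartheta_2$ with smooth coefficients. This proves the claim about the cone angles.

Finally, replace $z_j$ by $tz_j$ in $r_j$ and $\theta_j$, keeping the coefficients in \eqref{eq:tau} fixed. For $t>0$ this produces the pullback of $tg$ by $\zeta\mapsto\zeta/t$. Over $\{1\leq|\zeta|\leq2\}$ these metrics depend smoothly on $t$ up to $t=0$. At $t=0$ we have $U=\tau_k[1]\tau_{k+1}[1]/|\zeta|$ and $\bC = \theta^kL(\tau_k[1],\theta\,\tau_{k+1}[1])$ with $\theta = \zeta/|\zeta|$. This is the flat cone $\R^4/\Gamma$ with $\Gamma = \Z^2/\langle v_0,v_n\rangle$.
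\end{proof}

\begin{rk}\label{rk:gap}
In the K\"ahler case $k=0$ the $v_j$ lie on an affine line, so $b_j\beta_j=\beta_{j-1}+\beta_{j+1}$ in the situation of (3). If $\frac23<\beta_j\leq1$ for all $j$, this forces $b_j=2$ and then $\beta_j=1$ for all $j$.
\end{rk}

\section{Cone angles and the period domain}\label{sec:period}

\subsection{The functions $F_j$}

Let $v=(v_0,\ldots,v_n)$ be unimodular with $n\geq2$ and $N:=|[v_0,v_n]|\neq0$. Let $W$ be the real vector space with basis $D_0,\ldots,D_{n-1}$, and let $W_j$ be the span of the first $j$ basis vectors. Let $\xi\in W^*$ be the coefficient of $D_0$, and put
$$H_{ab}=\langle D_{a+1},\ldots,D_{b-1}\rangle, \quad H = H_{0n}=\ker\xi=H_2(M(v),\R).$$
Define a tridiagonal symmetric form $Q$ on $W$ by $Q(D_j,D_j)=b_j$ and $Q(D_{j-1},D_j)=-1$, where $b_0:=[v_1,v_n]/[v_0,v_n]$. On $H$ this is minus the intersection form. The recurrence for the $v_j$ gives
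\begin{equation}\label{eq:minors}
\det Q|_{H_{ab}}=[v_a,v_b], \quad {\det}_j(Q+s\xi^2)=\frac{[v_j,v_n]}{[v_0,v_n]}+s[v_0,v_j].
\end{equation}
It also shows that
\begin{equation}\label{eq:eta}
\eta_j:=\sum_{i<j}[v_i,v_j]D_i \ \text{ is $Q$-orthogonal to $H_{0j}$},
\end{equation}
and that $\chi:=\eta_n/[v_0,v_n]$ spans the kernel of $Q$. Note that $\xi(\chi)=1$.

A \emph{period point} is a Euclidean inner product $h$ on $H$ such that $Q=h(R\,\cdot,\cdot)$ with $R^2=1$. We extend $h$ and $R$ to $W$ by declaring that $\chi\perp H$, $|\chi|^2=1/N$, and $R\chi=0$. Let $e_1,\ldots,e_n$ be the orthonormal basis obtained from $D_0,\ldots,D_{n-1}$ by the Gram-Schmidt process. Write $G_{ab}$ for the Gram determinant $\Gram(D_{a+1},\ldots,D_{b-1})$, and define
\begin{equation*}
F_j:=\frac{G_{0j}+G_{jn}}{N}\quad(0<j<n), \qquad F_0=F_n:=1.
\end{equation*}
By simultaneous diagonalization, every quadratic form on $H$ that is $\geq\pm Q$ dominates some period point.

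\begin{lemma}\label{l:F}
{\rm (1)} $G_{ab}\geq|[v_a,v_b]|$, with equality if and only if $H_{ab}$ is $R$-invariant.

{\rm (2)} $F_j=\Gram(D_0,\ldots,D_{j-1})$.

{\rm (3)} If $H_{ab}$ is $R$-invariant, then $F_j=(F_bG_{aj}+F_aG_{jb})/|[v_a,v_b]|$ for $a<j<b$.

{\rm (4)} The function $\max_{0<j<n}F_j$ attains its minimum on the set of period points.
\end{lemma}

\begin{proof}
(1) The compression of the isometry $R$ to $H_{ab}$ has determinant $[v_a,v_b]/G_{ab}$.

(2) Let $D_i^\vee$ be the $Q$-dual basis of $H$. Then $RD_i^\vee$ is the $h$-dual basis, and $G_{0n}=N$. By Jacobi's formula for complementary minors,
\begin{equation}\label{eq:jacobi}
G_{jn}=N\,\Gram(D_1^\vee,\ldots,D_j^\vee), \quad G_{0j}=N\,\Gram(D_j^\vee,\ldots,D_{n-1}^\vee).
\end{equation}
We have $D_0=\chi-D_1^\vee$. Since $Q$ is tridiagonal, $D_1^\vee\wedge D_1\wedge\cdots\wedge D_{j-1}=\pm D_1^\vee\wedge\cdots\wedge D_j^\vee$. Hence
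\begin{equation}\label{eq:chi}
\Gram(D_0,\ldots,D_{j-1})=|\chi|^2G_{0j}+G_{jn}/N \quad (0<j<n),
\end{equation}
while for $j=n$ this Gram determinant is $|\chi|^2N$.

(3) A vector is $Q$-orthogonal to $H_{ab}$ if and only if it is orthogonal to $H_{ab}$. In particular, $W_a\perp H_{ab}$. Thus $W_b/W_a$ with the quotient metric is the space $W$ of the subchain $(v_a,\ldots,v_b)$ with the period point $h|_{H_{ab}}$, except that its vector $\chi$ has squared length $F_b/(F_a|[v_a,v_b]|)$. Now apply \eqref{eq:chi}.

(4) The Hadamard-Fischer inequality gives $N|D_j|^2\leq G_{0,j+1}G_{j-1,n}$, so the sublevel sets are compact.
\end{proof}

\begin{definition}
Let $\beta(v)$ be the minimum in (4), and put $\beta(v)=\infty$ if $[v_0,v_n]=0$. We call $v$ \emph{subcritical} if $\beta(v)\leq1$ and \emph{supercritical} otherwise.
\end{definition}

By Lemma \ref{l:F}(1), a subcritical chain lies in the parallelogram with vertices $\pm v_0,\pm v_n$; compare \cite{ADN}. The next lemma lets us recognize $(Q,\xi)$ in other bases.

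\begin{lemma}\label{l:recog}
Let $Q'$ be a symmetric form and $\xi'$ a linear form on $\R^n$. Suppose that for each $j$ the polynomials $\det_j(Q'+s\xi'^2)$ and $\det_j(Q+s\xi^2)$ agree up to sign. Then $(Q,\xi)$ and $(Q',\xi')$ are identified by an upper triangular matrix with diagonal entries $\pm1$.
\end{lemma}

\begin{proof}
Let $m_j(s)$ be the minors of either pencil, and fix $s$ such that none of them vanishes. A unipotent triangular change of basis turns the form at $s$ into $\mathrm{diag}(m_j/m_{j-1})$. In this basis the coefficients $\xi_j$ of the linear form satisfy $m_{j-1}^2\xi_j^2=m_{j-1}\dot m_j-m_j\dot m_{j-1}$. For \eqref{eq:minors} the right-hand side equals $1$. So the signs in the hypothesis are all positive, and each $\xi_j$ is determined up to sign.
\end{proof}

\subsection{The minimizers}

\begin{proposition}\label{p:min}
Let $h$ be a period point with $\max_{0<j<n} F_j=\beta:=\beta(v)$. Then there exist $\ell_1,\ldots,\ell_{n-1}\geq0$, not all zero, such that the following hold with $\cJ:=\{0,n\}\cup\{j:\ell_j>0\}$.

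{\rm (1)} $F_j=\beta$ whenever $\ell_j>0$.

{\rm (2)} If $a<b$ are consecutive elements of $\cJ$, then $H_{ab}$ is $R$-invariant.

{\rm (3)} $(v_j/F_j)_{j\in\cJ}$ is a Hankel chain whose compact rods have lengths $\ell_j$.

{\rm (4)} Suppose that $\beta\leq1$. Let $h'$ be any period point of a subchain $(v_0,\ldots,v_b)$ with $b<n$, and let $F_j'$ be the associated numbers. Then
\begin{equation}\label{eq:compare}
\sum_{0<j<b}\ell_j\log(F_j'/\beta)\geq0.
\end{equation}
\end{proposition}

\begin{proof}
The other period points are the forms $h(e^Y\cdot,\cdot)$, where $Y$ is a symmetric endomorphism of $H$ that anticommutes with $R$. We extend $Y$ by $Y\chi=0$. At a minimum of $\max\log F_j$, some convex combination of the differentials of the largest functions vanishes. This gives $\ell_j$ satisfying (1) such that $h$ is critical for $\sum\ell_j\log F_j$. Along $h(e^{tY}\cdot,\cdot)$, each $F_j$ is a positive combination of exponentials in $t$ and hence is log-convex. So $h$ is a global minimum of $\sum\ell_j\log F_j$.

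Put $z_1=0$ and $z_{j+1}=z_j+\ell_j$, and define $Z$ by $Ze_j=z_je_j$. By Lemma \ref{l:F}(2), the derivative of $\log F_j$ in the direction $Y$ is $\sum_{i\leq j}\langle Ye_i,e_i\rangle$. As $\tr\,Y=0$, criticality means that $\tr(ZY)=0$ for all $Y$. Equivalently, the compression $Z_H$ of $Z$ to $H$ commutes with $R$.

(2) The space $E=\langle e_{a+1},\ldots,e_b\rangle$ is the eigenspace of $Z$ with eigenvalue $z_b$. Let $E_0$ be the largest $R$-invariant subspace of $E\cap H$. We claim that $E_0=H_{ab}$. If $w\in E_0$, then $w \in H_{0b}$ and $Rw\perp W_a$, so $Q(w,D_i)=0$ for $0\leq i<a$. This forces the coefficients of $D_1,\ldots,D_a$ in $w$ to vanish one after another. Thus $E_0\subset H_{ab}$.

On the other hand, the eigenspace $E'=\{w\in H:(Z-z_b)w\in\R\chi\}$ of $Z_H$ is $R$-invariant. If $\chi\not\perp E$, then $E'=E\cap H$ has dimension $b-a-1$. If $\chi\perp E$, then $E\subset E'$ has codimension at most $1$, so $E\cap RE$ has dimension at least $b-a-1$. The claim follows in both cases.

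(3) Let $W^\circ$ be the orthogonal complement of the sum of the spaces $H_{ab}$ in (2). It contains $\chi$ and is invariant under $R$ and $Z$, and $Z$ has simple spectrum on it. Let $V=\ker(R+1)\cap W^\circ$, $V'=V\oplus\R\chi$, and $k=\dim V$. Then $ZV\subset V'$. By the claim above, no eigenvector of $Z$ in $W^\circ$ lies in $V$ or is orthogonal to $V'$.

Put $V_{k+1}=V'$, $V_k=V$, and $V_{i-1}=V_i\cap Z^{-1}V_i$ for $1 \leq i\leq k$. Since $V$ has no nonzero $Z$-invariant subspace, induction shows that $\dim V_i=i$ and $V_{i+1}=V_i+ZV_i$. So if $w$ spans $V_1$, then $V$ and $V'$ consist of the vectors $p(Z)w$ with $\deg p<k$ and $\deg p\leq k$ respectively. Thus $V\subset V'$ is the flag of the spectral measure of $w$, all of whose weights are positive.

On $W^\circ$ the operators $1-2\Pi_V$ and $1-2\Pi_{V'}$ represent $Q+\xi^2/N$ and $Q-\xi^2/N$. On each discarded space $H_{ab}$ these forms have determinant $\pm1$ in an orthonormal basis. By \eqref{eq:minors} and Lemma \ref{l:F}(2), the vectors \eqref{eq:hat} of our flag are therefore, up to signs, the images of the $v_j/F_j$ $(j\in\cJ)$ under a fixed invertible linear map. This proves (3).

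(4) Let $H''$ be the $Q$-orthogonal complement of $H_{0b}$ in $H$. Since $h\geq\pm Q$, there is a period point $h''\leq h|_{H''}$ for $Q|_{H''}$. Let $\tilde F_j$ be the numbers associated with $h'\oplus h''$. If $j\geq b$, then $D_{j+1},\ldots,D_{n-1}$ and $D_j^\vee,\ldots,D_{n-1}^\vee$ lie in $H''$, so $\tilde F_j\leq F_j$ by \eqref{eq:jacobi}. In particular $\tilde F_b\leq1$, so $\tilde F_j\leq F_j'$ for $j<b$ by Lemma \ref{l:F}(3). Now \eqref{eq:compare} follows from $\sum\ell_j\log F_j\leq\sum\ell_j\log\tilde F_j$.
\end{proof}

\section{An almost critical chain}\label{sec:chain}

Let $u=(2,-1)$, $e=(0,1)$, and $f_l=(1,l)$. Then
$$[u,f_l]=2l+1, \quad [u,e]=2, \quad [f_l,e]=1, \quad [f_l,f_{l'}]=l'-l.$$
Fix $m=1000$. Our manifold is $M=M(v^\infty)$, where $v^\infty$ is the unimodular chain
\begin{equation*}
u,\ f_{-1},\ f_0,\ (e,f_0)^m,\ f_1,\ (e,f_1)^m,\ f_2,\ (e,f_2)^m,\ \ldots
\end{equation*}
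and the exponent means repetition. The vector $f_J$ first occurs at the index $n(J)=2+(2m+1)J$. We write $v^{[J]}$ for the initial segment that ends there. For $K\geq1$ we also consider the infinite chain $w^K$ obtained by continuing $v^{[K]}$ more sparsely:
\begin{equation*}
u,\ f_{-1},\ \ldots,\ f_K,\quad e,\ f_{K+1},\ f_{K+2},\quad e,\ f_{K+3},\ f_{K+4},\quad\ldots
\end{equation*}

\subsection{Lower bounds}

\begin{lemma}\label{l:super}
Every subchain of $v^\infty$ is supercritical. So is every subchain of $w^K$, except possibly for the initial segments ending in some $f_J$ with $J>K$.
\end{lemma}

\begin{proof}
Suppose that a subchain, relabeled as $(v_0,\ldots,v_n)$, has a period point with all $F_j\leq1$. Lemma \ref{l:F}(1) shows that $N\geq2$ and that no interior vector equals $\pm v_0$ or $\pm v_n$. It also shows that if $|[v_0,v_j]|+|[v_j,v_n]|=N$, then $F_j=1$ and $H_{0j},H_{jn}$ are $R$-invariant.

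Assume first that $u$ does not occur. Then $N\geq2$ forces both ends to be of type $f$, so the last observation applies to every $v_j$ of type $f$. There are never three consecutive vectors of type $f$, so some interior $v_j$ is $\pm e$. Then $H_{j-1,j+1}=H_{0,j+1}\cap H_{j-1,n}$ is invariant. Hence $[v_{j-1},v_{j+1}]$ is nonzero and so equals $\pm1$. Lemma \ref{l:F}(3) now gives $F_j=F_{j-1}+F_{j+1}=2$, a contradiction.

Among the initial segments, only $(u,f_{-1},f_0,e)$ and the $v^{[J]}$ with $J\geq1$ remain. In the first case $F_2=1$ and $H_{02}$ is invariant, so $F_1=2$ as before.

Consider $v^{[J]}$, for which $N=2J+1$. Identify $\xi$ with the vector $N\chi=\sum\xi_ie_i$, and put $\gamma_j=\xi_1^2+\cdots+\xi_j^2$. The distance from $D_0$ to $H_{0j}$ is $\gamma_j^{-1/2}$, so $\gamma_j=G_{0j}/F_j$. Also $\gamma_n=N$. Let $j$ be one of the $m+1$ indices with $v_j=\pm f_{J-1}$. Then
$$N-2\leq G_{0j}\leq\gamma_j\leq N.$$
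Put $t=\gamma_j-(N-2)\in[0,2]$ and $q=(N-2)/G_{0j}$, so that $1/(1+t)\leq q\leq1$.

Let $\Pi$ be the orthogonal projection onto $H_{0j}$. The compression $\Pi R\Pi$ is a contraction of $H_{0j}$ with determinant $\pm q$, so its singular values are at least $q$. Since $R$ is an isometry on $H$, it follows that $\|(1-\Pi)R\Pi\|\leq\sqrt{1-q^2}$. Write $\xi=\xi'+\xi''$ with $\xi'\in W_j$ and $\xi''\perp W_j$. Then $\eta_j/F_j=\pm q\xi'+\eta'$ with $\eta'\in H_{0j}$. By \eqref{eq:eta} and $R\xi=0$, we have $\Pi R\eta'=\pm q\,\Pi R\xi''$. Hence
$$|\eta'|^2\leq(1-q^2)|\xi''|^2 = (1-q^2)(2-t)\leq\frac{t(4-t^2)}{(1+t)^2}\leq\frac{9}{10}.$$
The $e_j$-component of $\eta_j/F_j$ is $(F_{j-1}F_j)^{-1/2}\geq1$. Therefore $\xi_j^2\geq(1-\sqrt{0.9})^2>1/400$. Summing over the last $m$ of our indices gives $\gamma_n>N-2+m/400>N$, a contradiction.
\end{proof}

\subsection{Upper bounds}

From now on $c,C$ denote positive constants that are independent of $J$ and $K$.

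\begin{lemma}\label{l:sub}
Some initial segment of $w^K$ that ends in $f_J$ with $K<J\leq CK$ is subcritical.
\end{lemma}

\begin{proof}
Let $J>K$, and suppose that the initial segment $(v_0,\ldots,v_n)$ ending in $f_J$ has $\beta>1$. We must show that $J\leq CK$. Apply Proposition \ref{p:min}, and let $a\leq b$ be the first and last indices with $\ell_j>0$. All indices between them lie in $\cJ$, since by Lemma \ref{l:F}(3) a gap would be a subcritical subchain not containing $u$. So Proposition \ref{p:min}(3) and \eqref{eq:dj} give
\begin{equation}\label{eq:count}
2J+1<|[v_0,v_a]|+(b-a)+|[v_b,v_n]|.
\end{equation}
For $n(K) \leq i<n$ put $l_i=l$ if $v_i=\pm f_l$, and $l_i=l+\frac12$ if $v_i$ lies between $f_l$ and $f_{l+1}$. Then $l_i$ increases by at least $\frac12$ at each step, and
$$|[v_0,v_i]|\leq2l_i+1, \quad |[v_i,v_n]|\leq J-l_i+\tfrac12\leq2(J-l_i), \quad i\leq n(K)+\tfrac32l_i.$$
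If $a\geq n(K)$, the right-hand side of \eqref{eq:count} is at most $2J+1$, which is absurd. So $a<n(K)$, and then the right-hand side is at most $CK+\frac32J$.
\end{proof}

The next result is the screening estimate mentioned in the Introduction. For $j\geq1$, let $\lambda_j$ be the largest $l$ such that $f_l$ occurs among $v_1^\infty,\ldots,v_j^\infty$. Put
$$\delta_J=\frac{(\log\log J)^2}{\log J}.$$

\begin{proposition}\label{p:screen}
For $J\gg1$ the chain $v^{[J]}$ has a period point such that
\begin{equation*}
F_j\leq\frac12\Big(1+\frac{\lambda_j}{J}\Big)+C\delta_J \quad\text{for all}\ \,0<j<n(J).
\end{equation*}
\end{proposition}

\begin{proof}
We attach one coordinate to each step of the chain and order the coordinates accordingly. The step $u\to f_{-1}$ gets $x_0$, and the step $f_{l-1}\to f_l$ gets $x_{l+1}$ $(0\leq l\leq J)$. The two steps of the $i$-th excursion $f_l\to e\to f_l$ get $p_i$ and $q_i$ $(1\leq i\leq\nu:=mJ)$. Let
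$$Q'=-\tfrac12x_0^2+\sum_{l\geq1}x_l^2+2\sum p_iq_i, \quad \psi=x_0+2\sum p_i, \quad \xi'=\psi+2\sum_{l\geq1}x_l.$$
The minor $\det_j(Q'+s\xi'^2)$ is $\pm(\frac12+(2l+1)s)$ if $v_j=\pm f_l$, and is $\pm2s$ if $v_j=\pm e$. In both cases it is $\pm(\frac12[v_j,e]+s[u,v_j])$. After a shift of $s$ by $-1/(2N)$, where $N=2J+1$, this agrees with \eqref{eq:minors}. By Lemma \ref{l:recog} we may therefore assume that $\xi=\xi'$ and $Q=Q'-\xi^2/(2N)$.

Put
$$\alpha=\frac{2\log\log J}{\log J}, \quad a=1-\frac1\nu, \quad \omega(t)=|1-ae^{it}|^{2\alpha}.$$
Let $p(t)$ and $q(t)$ be the trigonometric polynomials with coefficients $p_1,\ldots,p_\nu$ and $q_1,\ldots,q_\nu$. Define
$$h_0=\tfrac12x_0^2+\sum_{l\geq1}x_l^2+\int_0^{2\pi}(\omega^{-1}|p|^2+\omega|q|^2)\frac{dt}{2\pi}.$$
Then $h_0-Q'\geq0$ and $h_0+Q'\geq2\sum_{l \geq 1} x_l^2\geq(\xi-\psi)^2/(N+1)$. We need two more properties of $h_0$.

First, we use the strong Szeg\H{o} theorem \cite[Ch.~6]{Sim} in the following form: the Toeplitz determinants of a smooth positive symbol $\exp\sum_{l\neq0}c_le^{ilt}$ increase to the limit $\exp\sum_{l>0}l|c_l|^2$. For $\omega^{\pm1}$ this limit is $(1-a^2)^{-\alpha^2}\leq\nu^{\alpha^2}$. Hence for all $j$,
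\begin{equation}\label{eq:szego}
{\det}_j\,h_0\leq\tfrac12\nu^{2\alpha^2}\leq\tfrac12+C\delta_J.
\end{equation}

Second, let $\kappa(t)=e^{it}+\cdots+e^{i\nu t}$. The mean of $|\kappa|^2$ is $\nu$, and the mean of $|(1-ae^{it})\kappa|^2$ is at most $3$. By H\"older's inequality the mean of $\omega|\kappa|^2$ is at most $3\nu^{1-\alpha}$. Since $\sum p_i$ is the mean of $p\bar\kappa$, the dual norms with respect to $h_0$ satisfy
\begin{equation}\label{eq:dual}
|\psi|^2\leq2+12\nu^{1-\alpha}\leq\frac{CJ}{(\log J)^2}, \quad \big|\xi|_{W_j}\big|^2\leq4(\lambda_j+1)+|\psi|^2.
\end{equation}

Now put $\epsilon=1/N+1/\log J$ and
$$h_1=h_0-\frac{1-2\epsilon}{2N}\xi^2+\frac{\log J}{N}\psi^2.$$
Clearly $h_1\geq Q$. By the Cauchy-Schwarz inequality,
$$N(h_1+Q)\geq\frac{(\xi-\psi)^2}{1+1/N}+(\log J)\psi^2-(1-\epsilon)\xi^2\geq\frac{\xi^2}{1+\epsilon}-(1-\epsilon)\xi^2\geq0.$$
Since $\chi\in\ker Q$, the form $w\mapsto\min_t h_1(w+t\chi)$ on $H$ is also $\geq\pm Q$, so it dominates a period point. The extension of this period point to $W$ is at most $h_1+\xi^2/N$. By Lemma \ref{l:F}(2),
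$$F_j\leq({\det}_j\,h_0)\Big(1+\frac{1+2\epsilon}{2N}\big|\xi|_{W_j}\big|^2\Big)\Big(1+\frac{\log J}{N}|\psi|^2\Big).$$
The proposition now follows from \eqref{eq:szego} and \eqref{eq:dual}.
\end{proof}

\section{The main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{th:cone}(1)--(2)}

Let $v^K=(v_0,\ldots,v_{n_K})$ be the shortest subcritical initial segment of $w^K$, and put $\beta_K=\beta(v^K)\leq1$. By Lemmas \ref{l:super} and \ref{l:sub}, it ends in some $f_J$ with $K<J\leq CK$, and all of its proper subchains are supercritical.

Apply Proposition \ref{p:min} to $v^K$. We claim that all $\ell_j$ are positive. Otherwise there are consecutive elements $a,b$ of $\cJ$ with $b\geq a+2$ and $(a,b)\neq(0,n_K)$. Then $F_a,F_b\geq\beta_K\geq F_j$ for $a<j<b$. By Lemma \ref{l:F}(3) the proper subchain $(v_a,\ldots,v_b)$ is subcritical, a contradiction.

Thus $(v_0,v_1/\beta_K,\ldots,v_{n_K-1}/\beta_K,v_{n_K})$ is a Hankel chain. Proposition \ref{p:metric} yields a Ricci-flat ALE metric $g_K$ on $M_K=M(v^K)$ with cone angle $2\pi\beta_K$ along $\Sigma_K=\bigcup D_j$ and with $|\Gamma_K|=2J+1$. Applying Lemma \ref{l:F}(1) to the vector $f_{J-1}$ shows that $\beta_K\geq2J/(2J+1)$. Finally, $u=f_{-1}+f_0$, so $D_1$ has self-intersection $\pm1$ and $M_K$ is not spin. \hfill $\Box$

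\subsection{Uniform control of the turning points}

Let $0=z_1<\cdots<z_{n_K}$ be the turning points of $g_K$, so that $\ell_j=z_{j+1}-z_j$. We suppress their dependence on $K$. The numbers $d_j$ of the Hankel chain of $g_K$ lie in $[1,4]$.

\begin{lemma}\label{l:spread}
There exist $c>0$ and $j_0$, independent of $K$, such that
\begin{equation}\label{eq:spread}
z_j\geq z_{\lfloor\sqrt j\rfloor}\exp\Big(c\Big(\frac{\log j}{\log\log j}\Big)^2\Big) \quad\text{for}\ \,j_0\leq j\leq n_K.
\end{equation}
\end{lemma}

\begin{proof}
For $1\ll J\leq K$, insert the period point of Proposition \ref{p:screen} into \eqref{eq:compare}. Since $\beta_K\geq1-1/J$, we have $\log(F_j'/\beta_K)\leq C\delta_J-(J-\lambda_j)/(2J)$. Moreover, $\lambda_j<J'$ for $j<n(J')$. Hence for all $J'<J$,
$$\frac{J-J'}{2J}\,z_{n(J')}\leq C\delta_J\,z_{n(J)}.$$
In particular, $z_{n(J)}\geq2z_{n(J')}$ as soon as $J'\leq(1-4C\delta_J)J$.

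Now let $1 \ll j\leq n_K$. Since $n_K\leq CK$, there is a $J\leq K$ with $n(J)\leq j$ and $J\geq cj$. Starting from this $J$, we can iterate the doubling inequality at least $c(\log j)/\delta_j$ times before the index drops below $\sqrt j$.
\end{proof}

The next lemma excludes bubbling.

\begin{lemma}\label{l:nobubble}
Fix $I=\{a+1,\ldots,b\}$ with $b\geq a+2$. There is no sequence $K\to\infty$ along which, after a translation and a dilation, the $z_j$ with $j\in I$ stay bounded while $\sum_{j\notin I}1/|z_j|\to0$.
\end{lemma}

\begin{proof}
Suppose that there is one. Let $(\mu,k)$ be the data that define $g_K$. We use the superscripts ``in'' and ``out'' for the restrictions of $\mu$ to $I$ and to its complement. For $0\leq p,q\leq|I|$ put
$$c_p=\tau^{\rm out}_{k-p}[|x|^{2p+1}], \quad \pi_{pq}=c_pc_q\,\tau_p^{\rm in}[1]\,\tau^{\rm in}_{q+1}[1],$$
where determinants with a negative index are zero. Splitting the sum \eqref{eq:tau} gives
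\begin{equation}\label{eq:split}
\tau_k[\phi]=\sum_{S\subset I}\Delta_S^2\prod_{i\in S}w_i\phi(z_i)\cdot\tau^{\rm out}_{k-|S|}\Big[\phi\prod_{i\in S}(x-z_i)^2\Big].
\end{equation}
Suppose that $\phi=|x|(1+O(1/|x|))$ is positive outside $I$. Then the last factor is $c_{|S|}(1+o(1))$, because it is a sum of positive terms and $\sum_{j\notin I}1/|z_j|\to0$. Likewise, the corresponding factor for $\tau_{k+1}[1/r]$ at a fixed $\zeta$ is $c_{|S|-1}(1+o(1))$ if $S\neq\emptyset$.

Evaluate $U=AB$ at $\zeta=i\rho$ for a fixed $\rho\geq1$, and use \eqref{eq:Ubounds}. We get
$$\limsup_{K\to\infty}\pi_{pq}\,\rho^{p-q-1}\leq C\rho^{-1},$$
with $C$ independent of $\rho$. So all $\pi_{pq}$ are bounded, and $\pi_{pq}\to0$ for $p>q$. Since $\pi_{pp}\pi_{qq}=\pi_{pq}\pi_{qp}$, we may assume that all $\pi_{pp}$ converge and that at most one of the limits is nonzero.

Let $a\leq i\leq b$ and $l\in I$. The function $\phi=(z_l-x)\epsilon_i$ equals $|z_l-x|$ outside $I$. By the Cauchy-Schwarz inequality,
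$$w_l\,\tau_p^{\rm in}[|z_l-x|]^2\leq\tau_p^{\rm in}[1]\cdot w_l\,\tau_p^{\rm in}[(z_l-x)^2]\leq\tau_p^{\rm in}[1]\,\tau_{p+1}^{\rm in}[1].$$
So in \eqref{eq:split}, the terms with $|S|=p$ contribute at most $2\sqrt{\pi_{pp}}$ in total absolute value to $\sqrt{w_l}P^{\epsilon_i}(z_l)$. Since $d_l\geq1$, \eqref{eq:dj} shows that some $\pi_{pp}$ has a positive limit $\pi_\infty$. For this $p$,
$$\sqrt{w_l}\,P^{\epsilon_i}(z_l)=c_p\sqrt{w_l}\,\tau_p^{\rm in}[(z_l-x)\epsilon_i]+o(1).$$

Now apply \eqref{eq:bilinear} to both $(\mu,k)$ and $(\mu^{\rm in},p)$, noting that $\epsilon_j-\epsilon_i$ is supported in $I$ for $a\leq i,j\leq b$. We may assume that the flags of $(\mu^{\rm in},p)$ converge to a flag $V\subset V'$ in $\R^I$, with vectors $\hat v_j$ as in \eqref{eq:hat}. By \eqref{eq:flag} and because $\beta_K\to1$,
$$[v_i^\infty,v_j^\infty]=-\pi_\infty[\hat v_{i-a},\hat v_{j-a}] \quad (a\leq i,j\leq b).$$
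Here $\hat v_0=(1,1)$ and $\hat v_{b-a}=\pm(1,-1)$, so the subchain $(v_a^\infty,\ldots,v_b^\infty)$ has $N=2\pi_\infty$. Let $Q'=1-\Pi_V-\Pi_{V'}$, and let $\xi'$ be a vector of squared length $N$ in $V'\cap V^\perp$. Then the minors of $Q'+s\xi'^2$ are the minors \eqref{eq:minors} of this subchain. By Lemma \ref{l:recog}, the standard inner product of $\R^I$ gives a period point with all $F_j=1$. This contradicts Lemma \ref{l:super}.
\end{proof}

\subsection{Proof of Theorem \ref{th:growth}}

Pass to a subsequence along which all ratios $\ell_i/\ell_{i'}$ converge in $[0,\infty]$. We claim that the limits are finite and nonzero. Suppose that $\ell_i/\ell_{i'}\to0$. By \eqref{eq:spread} there is a fixed $j$ with $z_j\geq2z_{\max(i,i')+1}$. So there is an index $b>i$ with $\ell_b/\ell_i\to\infty$, and we take the smallest one. Let $a$ be the largest index below $i$ with the same property, or $a=0$ if there is none. Then $z_b-z_{a+1}=O(\ell_i)$. For each fixed $j\notin\{a+1,\ldots,b\}$ we have $\ell_i/|z_j-z_b|\to0$, and \eqref{eq:spread} gives $z_j-z_b\geq j^2\ell_b$ for all large $j$, uniformly in $K$. This contradicts Lemma \ref{l:nobubble}.

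We now normalize $\ell_1=1$. Then the turning points converge to a strictly increasing sequence. Uniformly in $K$, and hence in the limit,
\begin{equation}\label{eq:final}
z_j\geq\exp(c(\log j/\log\log j)^2) \quad (j\geq j_0).
\end{equation}

Next we bound $U$ from below. In the quadrant $\{z\leq0\}$ we have $r_j\geq|\zeta|$ for all $j$. By \eqref{eq:Ubounds}, $|\zeta|U$ is therefore nondecreasing along rays from the origin in this quadrant, so $U\geq1/(2|\zeta|)$ there. By \eqref{eq:Ubounds} again, $U$ is nonincreasing in $\rho$ and $|d\log U|\leq1/\rho$. Hence on all of $\bH$,
\begin{equation}\label{eq:lower}
U(\zeta)\geq U(z+i|\zeta|)\geq c\,U(i|\zeta|)\geq c/|\zeta|.
\end{equation}

To pass to the limit, fix a point of $\bH$ and a nearest limiting turning point, with index $j$. On a small complex neighborhood of this point in the variables $(z,\rho)$, the functions $r_i,\theta_i$ with $i\neq j$ are holomorphic. They satisfy
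$$|\theta_i+1|+\Big|\log\frac{r_i}{1+z_i}\Big|\leq\frac{C}{1+z_i},$$
and the sum of the right-hand sides is uniformly bounded by \eqref{eq:final}. Write $B=B'+r_jB''$ and $r_jA=A'+r_jA''$, where the coefficients only involve the $r_i$ with $i\neq j$. By \eqref{eq:tau}, these coefficients are bounded by $C$ times the values of $B$ and $A$, respectively, at $\zeta=-1$. The product of these two values is bounded by \eqref{eq:Ubounds}.

Similarly, $\bC^\pm=\bv[\phi]$, where $\phi(z_j)=\pm1$ and $\phi(z_i)=\theta_i$ for $i\neq j$. We have $|P^\phi(z_i)|\leq CB_i$. By \eqref{eq:bilinear} and \eqref{eq:dj},
$$|[\bv[\epsilon_l],\bC^\pm]|\leq C\sum_i d_i|\phi(z_i)-\epsilon_l(z_i)|\leq C \quad (l=0,1),$$
so $\bC^\pm$ is uniformly bounded.

By Montel's theorem, the holomorphic functions from which $\tilde U = 2r_jU$ and $\bC$ are built subconverge. The limit of \eqref{eq:metric} is a Ricci-flat metric $g$ over $\{\rho>0\}$, nondegenerate by \eqref{eq:lower} and Proposition \ref{p:metric}(1). All properties of $\tilde U$ and $\bC^\pm$ that we used to analyze \eqref{eq:local} pass to the limit, where the rod vectors are those of $v^\infty$. Thus $g$ is a smooth metric on $M=M(v^\infty)$. It is complete by \eqref{eq:lower}, because the projection $M\to\bH$ is proper.

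The holonomy group of a simply connected Ricci-flat $4$-manifold is trivial, $\SU(2)$, or $\SO(4)$. In the first two cases the manifold is spin. Since $D_1$ has odd self-intersection, the holonomy of $g$ is $\SO(4)$.

It remains to prove \eqref{eq:main}. Write $\Omega(t)=\exp(C\sqrt{\log t}\,\log\log t)$, where $C$ may change from line to line. By \eqref{eq:final}, at most $\Omega(t)$ turning points lie below $t^2$, and $\sum_{j\geq2} z_j^{-1/2}<\infty$. So for $z\leq0$ and $|\zeta|=t\gg1$, \eqref{eq:Ubounds} gives
$$U\leq C\sum_j\frac{1}{t+z_j}\leq\frac{\Omega(t)}{t}.$$
Let $p$ be the fixed point over $\zeta=0$, and let $E_t\subset M$ be the preimage of $\{z\leq0,\ |\zeta|\leq t\}$. Integrating $\sqrt U$ along rays shows that $E_t$ lies in the ball of radius $\sqrt{t\,\Omega(t)}$ about $p$. On the other hand,
$$\vol_g(E_t)=4\pi^2\int_{\{z\leq0,\,|\zeta|\leq t\}}U\rho\,dz\,d\rho\geq\pi^2t^2.$$
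Choosing $t$ with $t\,\Omega(t)=r^2$ proves \eqref{eq:main}. \hfill $\Box$

\subsection{Proof of Theorem \ref{th:cone}(3)}

If the restricted holonomy of $g_K$ is not $\SO(4)$, then one half of its Weyl tensor vanishes. Suppose that this happens for infinitely many $K$. Applying the preceding argument to this sequence, we obtain a half-flat Ricci-flat metric on $M$. This is impossible because $M$ is simply connected and not spin. \hfill $\Box$

\section{Comments on the smooth ALE case}

A toric ALE metric with $n$ turning points has $n-1$ cone angles, but only $n-2$ rod lengths up to scale. This is why our construction makes all the angles equal but cannot prescribe their common value. The parameter that is lost is the dilation $r\partial_r$, the same vector field that underlies the volume inequality of \cite{BH}. In Theorem \ref{th:growth} the surplus equation is pushed off to infinity, at the cost of the factor $r^{-o(1)}$ in the volume.

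Our argument would produce a counterexample to the Bando-Kasue-Nakajima conjecture from any unimodular chain that has an odd $b_j$, has only supercritical proper subchains, and satisfies $\beta(v)=1$ exactly. We do not know of such a chain, and by the count above its existence would be an arithmetic coincidence. However, Theorem \ref{th:cone} shows that the numbers $\beta(v)$ of chains with the first two properties are not bounded away from $1$. So even for toric metrics, the conjecture cannot follow from a gap estimate for the cone angle that is uniform in $\Gamma$.

\end{document}
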